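\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\VV}{\mathbb V}
\newcommand{\MM}{\mathfrak M}
\newcommand{\ZZ}{\mathfrak Z}
\newcommand{\co}{\mathcal O}
\newcommand{\iso}{\cong}
\newcommand{\ori}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Hor}{Hor}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Eul}{Eul}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSpin}{\mathrm{GSpin}}

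\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{BigTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\theBigTheorem}{\Alph{BigTheorem}}

\begin{document}

\title{An arithmetic fundamental lemma for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be odd. On the supersingular Rapoport-Zink space of $\GSpin(n-2,2)$ with hyperspecial level, the locus
to which a given automorphism deforms has virtual dimension one. We compute its intersection number with the
special divisor of any cyclic vector, for every $n$. The answer is the derivative of an explicit weighted count
of lattices, with weights coming from the double cover of a general linear group. This gives an arithmetic
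fundamental lemma for the Gan-Gross-Prasad cycle of $\SO(n-1)\times\SO(n)$, whose intersection numbers were
known for general $n$ only in the minuscule case.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime. Let $\VV$ be a quadratic space over $\Q_p$ of dimension $n\ge2$ whose discriminant has
even valuation, and which contains no self-dual lattice. It is the space of special quasi-endomorphisms of a
supersingular Barsotti-Tate group, whose deformations up to quasi-isogeny form the $\GSpin$ Rapoport-Zink space
\cite{HP}. Let $\MM$ be the quotient of that space by $p^\Z$. It is a regular formal scheme of dimension $n-1$
with two connected components, and $\mathrm O(\VV)$ acts on it; see \S\ref{ss:rz}. An isometry $g$ has a fixed
locus $\MM^g$, and a nonzero $u\in\VV$ deforms along a divisor $\ZZ(u)$.

The fixed locus has virtual dimension one, but in general it has both horizontal and vertical components and is
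far from reduced. When $n=4$ and the discriminant is not a square, $\MM$ uniformizes a Hilbert modular surface at
an inert prime. In that setting Howard \cite{Ho} determined the components of the lifting locus of an
endomorphism coming from a special divisor, and intersected them with that divisor one at a time. We consider the
intersection problem in every dimension, for $g$ and $u$ in general position.

A pair $(g,u)$, consisting of an isometry and a vector of an $n$-dimensional quadratic space $V$, is
\emph{regular} if $u,gu,\dots,g^{n-1}u$ is a basis. Let $L$ be the $\Z_p$-span of this basis. The pair is
\emph{integral} if $gL=L\subset L^\vee$. For a regular pair on $\VV$ set
$$
\Int(g,u)=\Eul\big(\MM\times\MM,\ \co_{\mathrm{graph}(g)}\otimes^{\mathbb L}\co_{\ZZ(u)}\big),
$$
where $\ZZ(u)$ is embedded diagonally and $\Eul$ is the Euler characteristic. If $u$ has unit norm then
$\ZZ(u)$ is the Rapoport-Zink space of $u^\perp$, and this is the local intersection number arising in the
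arithmetic Gan-Gross-Prasad conjecture \cite{GGP}. For unitary groups the corresponding number is a derivative of
a Jacquet-Rallis orbital integral, by W.~Zhang's arithmetic fundamental lemma \cite{Z1,Z2,MZ}. For orthogonal
groups the problem was formulated by Li and Zhu \cite{LZhu}, and solved by them and by He, Li and Zhu \cite{HLZ}
in the \emph{minuscule} case $pL^\vee\subset L$. The cases $n\le3$ are covered by the theory of Gross and Keating
\cite{GK}. To our knowledge no general formula had been conjectured.

Here is the formula. Given an integral regular pair, let $A=\Z_p[t]$ act on the finite module $M=L^\vee/L$
through $t\mapsto\delta=(2-g-g^{-1})/4$, and define ideals $\mathfrak a\subset\mathfrak b$ of finite colength by
$$
\mathfrak a=\Ann_A(M),\qquad \mathfrak b=\Ann_A\big((g-g^{-1})M\big).
$$
For an ideal $J\supset\mathfrak b$ and $i\in\{0,1\}$ put $N_i(J)=J/((t-i)J+\mathfrak a)$. The \emph{weight}
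$w(N)$ of such a finite $\Z_p$-module is zero unless $N$ is a direct sum of cyclic modules of even length, in
which case it is $\pm|\wedge^2N|^{1/2}$. The sign is the Legendre symbol of a determinant, and is specified in
Definitions \ref{Def:weight} and \ref{Def:P}. Set
\begin{equation}\label{P}
P(g,u;X)=\sum_{\mathfrak b\subset J\subset A}w(N_0(J))\,w(N_1(J))\,X^{\len(A/J)}\in\Z[X].
\end{equation}
If the pair is not integral set $P(g,u;X)=0$.

The value of this polynomial at $X=1$ is the orbital integral of the unit element for the orthogonal group. Let
$\Orb(g,u)$ be the number of self-dual lattices in $V$ which contain $u$ and are stable under $g$.

\begin{BigTheorem}\label{ThmA}
If the discriminant of $V$ has even valuation, then $P(g,u;1)=\Orb(g,u)$ for every regular pair on $V$.
\end{BigTheorem}

\begin{proof}
This is Proposition \ref{Prop:FL}.
\end{proof}

In particular $P$ vanishes at $X=1$ for pairs on $\VV$. Our main result computes its derivative.

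\begin{BigTheorem}\label{ThmB}
For every odd $p$, every $n\ge2$, and every regular pair $(g,u)$ on $\VV$,
$$
\Int(g,u)=-2\,\frac{d}{dX}P(g,u;X)\Big|_{X=1}.
$$
\end{BigTheorem}

\begin{proof}
This is Proposition \ref{Prop:AFL}.
\end{proof}

The factor $2$ accounts for the two components of $\MM$. For vectors of unit norm we obtain the arithmetic
fundamental lemma for $\SO(n-1)\times\SO(n)$.

\begin{BigTheorem}\label{ThmC}
Suppose $u\in\VV$ has unit norm. Let $\MM'\subset\MM$ be the Rapoport-Zink space of $u^\perp$, and let
$\Delta\subset\MM'\times\MM$ be the graph of the inclusion. If $g\in\SO(\VV)$ and $(g,u)$ is regular, then
$$
\Eul\big(\MM'\times\MM,\ \co_\Delta\otimes^{\mathbb L}\co_{(1\times g)\Delta}\big)=-2P'(g,u;1).
$$
\end{BigTheorem}

\begin{proof}
By base change, the left side and $\Int(g,u)$ both compute the derived pullback of the diagonal of
$\MM\times\MM$ along the map $x\mapsto(x,gx)$ on $\MM'=\ZZ(u)$. Apply Theorem \ref{ThmB}.
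\end{proof}

The polynomial $P$ is a metaplectic analogue of the Jacquet-Rallis orbital integral (Remark
\ref{Rem:metaplectic}). Mao and Wan \cite{MW} have recently introduced a relative trace formula for the
orthogonal Gan-Gross-Prasad period and proved its fundamental lemma. Theorem \ref{ThmA} is a statement of the
same kind. We do not use their work and have not compared the two linear sides, nor do we develop a global trace
formula here. We also do not treat irregular pairs, so the improper intersections of \cite{Ho} are not a special
case of our results.

The proofs follow a known pattern. A vector of unit norm reduces the problem to dimension $n-1$, and the Weil
representation then forces the identity for all vectors. This is the method of Zhang \cite{Z2}, and in its local
form of Beuzart-Plessis \cite{BP}. The difficulty for orthogonal groups is to find an analytic side compatible
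with both steps. Formula (\ref{P}) depends only on $M$, which makes the first step immediate. The second rests on
a Fourier identity for the weights (Proposition \ref{Prop:fourier}), from which we deduce that $P$ is a Whittaker
function. On the geometric side we never need the multiplicities of the vertical components. They are controlled
by the local modularity theorem of Li and Zhang \cite{LZ}. The horizontal components are controlled by the CM
values of Borcherds products \cite{BKY,HM}.

\subsection{Notation}

Normalize $\ord(p)=1$. Let $\chi$ be the Legendre symbol on $\Z_p^\times$, and let $\psi$ be the standard
character of $\Q_p$ with kernel $\Z_p$. Put $G(y)=\int_{\Z_p}\psi(yx^2)\,dx$ and $\gamma=p^{1/2}G(1/p)$. Then
\begin{equation}\label{gauss}
\gamma^2=\chi(-1),\qquad G(\epsilon p^{-j})=p^{-j/2}(\chi(\epsilon)\gamma)^{j^2}
\qquad(\epsilon\in\Z_p^\times,\ j\ge0).
\end{equation}
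A \emph{finite module} is a $\Z_p$-module $N$ of finite length $\len N$. Its dual is
$N^\vee=\Hom(N,\Q_p/\Z_p)$, and $p^{j(\varphi)}$ denotes the order of $\varphi\in N^\vee$.

The bilinear form of a quadratic form $Q$ is $(x,y)=Q(x+y)-Q(x)-Q(y)$. A Schwartz function on a quadratic space
over $\Q_p$ is \emph{spherical} if it is fixed by $\SL_2(\Z_p)$ in the Weil representation. Equivalently, the
function and its Fourier transform are both supported on $\{Q\in\Z_p\}$.

Let $\F$ be an algebraic closure of $\F_p$, let $\breve\Z_p$ be its ring of Witt vectors, and let $\bar\co$ be
the ring of integers in an algebraic closure of $\breve\Z_p[1/p]$. We write $\A^p$ for the finite adeles away from
$p$.

\section{Preliminaries}

In \S\ref{ss:oriented} and \S\ref{ss:pairs} we complete the definition of $P$ and show that it is unchanged when
a vector of unit norm is split off. In \S\ref{ss:whittaker} we recall the local Siegel-Weil formula for binary
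forms.

\subsection{Oriented modules}\label{ss:oriented}

A finite module $N$ has a determinant $\det N$, the tensor product of its composition factors. This is an
$\F_p$-line placed in degree $\len N$. Any filtration identifies $\det N$ with the product of the determinants of
the graded pieces, compatibly with refinement. Products are graded commutative, so interchanging factors of
degrees $a$ and $b$ introduces $(-1)^{ab}$; see \cite[\S4]{De}. An \emph{orientation} $o_N$ is a generator of
$\det N$, taken modulo squares in $\F_p^\times$. A generator $e$ of a cyclic module of order $p^\nu$ defines the
orientation
$$
\ori e=(p^{\nu-1}e)\cdots(pe)(e),
$$
and $\ori{\epsilon e}=\epsilon^\nu\ori e$ for a unit $\epsilon$. If $N$ is the direct sum of cyclic modules with
generators $e_1,\dots,e_r$, then $\ori{e_1}\cdots\ori{e_r}$ is unchanged by transvections
$e_i\mapsto e_i+xe_j$. Call $N$ \emph{even} if all summands have even length. In that case the product is also
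unchanged by permutations and rescalings, and so is a \emph{canonical} orientation.

\begin{Def}\label{Def:weight}
The weight of an oriented finite module $N$ is $w(N)=0$ if $N$ is not even. If $N$ is even then
$w(N)=\pm|\wedge^2N|^{1/2}$, with the plus sign exactly when $o_N$ is canonical.
\end{Def}

If the summands have lengths $\nu_1\ge\dots\ge\nu_r$ then $\len\wedge^2N=\sum(i-1)\nu_i$. For
$\varphi\in N^\vee$ put $\ori\varphi=\ori e$, where $e\in N/\ker\varphi$ satisfies $\varphi(e)=p^{-j(\varphi)}$.
If $N$ is oriented we always orient the kernel by
$$
o_N=\ori\varphi\,o_{\ker\varphi}.
$$

\begin{Lem}\label{Lem:stairs}
Let $N=\bigoplus_{i=1}^r(\Z/p^{\lambda_i})e_i$ and $\varphi(e_i)=p^{-s_i}$, where
$0\le s_i-s_{i+1}\le\lambda_i-\lambda_{i+1}$ and all symbols with index $r+1$ are zero. Then $\ker\varphi$ is the
direct sum of the cyclic modules generated by $k_i=p^{s_i-s_{i+1}}e_i-e_{i+1}$, which have lengths
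$\lambda_i-s_i+s_{i+1}$. If either $N$ or $\ker\varphi$ is even, then
$$
\ori{k_1}\cdots\ori{k_r}\ori\varphi=\ori{e_r}\cdots\ori{e_1}.
$$
\end{Lem}

\begin{proof}
Filter $N$ by the spans of $e_i,\dots,e_r$. The $i$-th graded piece of $\ker\varphi$ is generated by $k_i$ and has
the stated length, and $k_i$ itself has this order. The $i$-th graded piece of the image is generated by $e_i$;
call the resulting orientation $d_i$. Then $\ori{e_i}=\ori{k_i}d_i$ and $\ori\varphi=d_r\cdots d_1$. Either all
the products $\ori{k_i}d_i$ or all the $\ori{k_i}$ have even degree, so rearranging the factors introduces no
sign.
\end{proof}

\subsection{Regular pairs}\label{ss:pairs}

Let $(g,u)$ be a regular pair on $V$, and put $\eta=(g-g^{-1})/4$. Then $\delta$ is self-adjoint, $\eta$ is
skew-adjoint, $\eta^2=\delta(\delta-1)$, and $g=1-2\delta+2\eta$. Hence $V$ is the orthogonal sum of
$V^+=\Q_p[\delta]u$ and $V^-=\eta V^+$. Let $h(t)$ be the characteristic polynomial of $\delta$ on $V^-$. Its
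characteristic polynomial on $V^+$ is $dh$ for a monic divisor $d$ of $t(t-1)$, and we write $dd^*=t(t-1)$. Define
a polynomial $b$ with $\deg b<\deg(dh)$ by
$$
\tfrac12(u,r(\delta)u)=\Res\frac{rb}{dh}\qquad(r\in\Q_p[t]),
$$
where $\Res$ is the sum of the residues at the finite poles.

\begin{Lem}\label{Lem:ideals}
The pair is integral if and only if $h,b\in A$. In that case $\mathfrak a=(dh,d^*b)$ and $\mathfrak b=(h,b)$.
\end{Lem}

\begin{proof}
The lattice $L$ is $g$-stable exactly when $h\in A$, and then $L=Au\oplus A\eta u$. The residue pairings on
$A/(dh)$ and $A/(h)$ are perfect, so the duals of the two summands are $b^{-1}Au$ and $(d^*b)^{-1}A\eta u$. This
proves the first claim, and gives $M\iso A/(dh,b)\oplus A/(h,d^*b)$. The formula for $\mathfrak a$ follows since
$(d,d^*)=A$. By adjointness, $r\eta$ kills one summand of $M$ if and only if it kills the other. It kills the
first if and only if $rb^{-1}\eta u\in A\eta u$, that is, $r\in(h,b)$.
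\end{proof}

Fix $i\in\{0,1\}$, abbreviate $\vartheta=t-i$, and let $J\supset\mathfrak b$. The lemma gives
\begin{equation}\label{generator}
\vartheta J+\mathfrak a=\vartheta J+Aa,\qquad
a=\begin{cases}h&\text{if }d(i)\ne0,\\ b&\text{if }d(i)=0.\end{cases}
\end{equation}
Here $a(i)\ne0$, because $\mathfrak a$ has finite colength. For any $a\in J$ with $a(i)\ne0$ the finite module
$B=A/(\vartheta J+Aa)$ sits in two exact sequences
$$
0\to J/(\vartheta J+Aa)\to B\to A/J\to0,\qquad
0\to A/J\xrightarrow{\ \vartheta\ }B\to\Z_p/(a(i))\to0.
$$

\begin{Def}\label{Def:P}
Orient $J/(\vartheta J+Aa)$ by the element $o$ satisfying
\begin{equation}\label{rule}
o\cdot\varepsilon=\ori1\cdot\vartheta\varepsilon\quad\text{in }\det B,
\end{equation}
where $\varepsilon$ is any generator of $\det(A/J)$. This is the orientation of $N_i(J)$ used in (\ref{P}).
\end{Def}

With $a$ as in (\ref{generator}) the two sequences depend only on $J$ and $\mathfrak a$. Thus $P$ depends only on
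$M$ with its action of $g$. In particular $P$ is constant near any integral regular pair, as is $\Orb$.

\begin{Rem}
If $g^2-1$ is invertible on $M$ then $N_0(J)=N_1(J)=0$, and the product of the weights is
$\chi(\det(t(t-1)\mid A/J))$. If moreover $pM=0$, write $A/\mathfrak b=\F_p[t]/(\prod\pi^{m_\pi})$ with the $\pi$
distinct and irreducible. Then
$$
P=\prod_\pi\sum_{j=0}^{m_\pi}(\epsilon_\pi X^{\deg\pi})^j,
$$
where $\epsilon_\pi=\pm1$ according as $t(t-1)$ is or is not a square modulo $\pi$. Theorem \ref{ThmB} becomes the
product formula of \cite{LZhu,HLZ}.

For an example which is not minuscule take $d=t$, $h=t+\epsilon p^2$, and $b=p^3t+p^{10}$, with $\epsilon$ a
nonsquare unit. Then $n=3$ and $P=1+pX^2-pX^3-X^5$. The number $-P'(1)=p+5$ is the Gross-Keating length for the
invariants $(0,2,3)$.
\end{Rem}

\begin{Rem}\label{Rem:metaplectic}
Suppose $d=1$, so that $n=2m$ and $\det g=1$. Then (\ref{P}) is a sum over $\delta$-stable lattices
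$Au\subset\Lambda\subset(Au)^\vee$ in $V^+\iso\Q_p^m$, with weights
$w(\Lambda/\delta\Lambda)\,w(\Lambda/(\delta-1)\Lambda)$. A matrix together with an orientation of its cokernel is
an element of a double cover of $\GL_m(\Q_p)$, and $w$ is a genuine bi-invariant function on this cover. So
$P(p^{-s})$ is, up to normalization, an orbital integral over $\GL_m(\Q_p)$ of a matrix, a vector and a covector
against $|\det|^s$. The choice of $w$ was suggested by the generating functions for standard $L$-functions on
covering groups \cite{BF,Gi}. We make no use of this interpretation.
\end{Rem}

Replacing $g$ by $-g$ replaces $t$ by $1-t$. This interchanges the two weights and multiplies each by
$\chi(-1)^{\len(A/J)}$, so $P(-g,u;X)=P(g,u;X)$.

Now suppose $(g,u)$ is integral and $Q(u)$ is a unit. As $Q(gu-u)+Q(gu+u)=4Q(u)$, after possibly replacing $g$ by
$-g$ the vector $r=gu-u$ has unit norm. The reflection $\sigma_r$ interchanges $u$ and $gu$, so $g'=\sigma_rg$
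fixes $u$. Regard $g'$ as an isometry of $u^\perp$, and let $u'$ be the projection of $r$ to $u^\perp$. We call
$(g',u')$ the \emph{reduction} of $(g,u)$.

\begin{Lem}\label{Lem:reduction}
The reduction is regular and integral, and has the same $P$ and $\Orb$ as $(g,u)$.
\end{Lem}

\begin{proof}
Any $\Z_p$-submodule which contains $r$, and on which $Q$ is integral, is stable under $\sigma_r$. It is
therefore $g$-stable if and only if it is $g'$-stable. It follows that $L=\Z_pu\oplus\Z_p[g']u'$, and that
$\Lambda'\mapsto\Z_pu\oplus\Lambda'$ matches the lattices counted by $\Orb$. Finally $\sigma_r$ acts trivially on
$L^\vee/L$, so the two pairs have the same $M$ with the same action.
\end{proof}

\subsection{Whittaker functions}\label{ss:whittaker}

Call an isometry \emph{separable} if its characteristic polynomial is separable. Such isometries are dense in
$\mathrm O(V)$. Fix a separable $g$ with integral characteristic polynomial, on a space $V$ whose discriminant
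has even valuation. Let $\Sigma\subset\{0,1\}$ be the set of roots of $d$. Then
$$
V=V_\Sigma\oplus W,\qquad V_\Sigma=\bigoplus_{i\in\Sigma}V_i,
$$
where $V_i$ is the line on which $\delta=i$. Put $K=\Q_p[g|_W]$, a quadratic \'etale extension of
$K_0=\Q_p[t]/(h)$. Its quadratic character is the Hilbert symbol $\chi_K(z)=(z,t(t-1))_{K_0}$, and we let $T$ be
its norm one torus. The space $W$ is a \emph{hermitian line}: a free $K$-module of rank one with a nondegenerate
hermitian norm $N_W:W\to K_0$, and $Q=\tr N_W$.

Keep $V_\Sigma$ and $K$ fixed, and let $W$ run over the finitely many classes of hermitian lines. Each
$V_\Sigma\oplus W$ has the same discriminant as $V$. Its Weil index is $+1$ if it contains a self-dual lattice,
and is $-1$ otherwise. Let $\mathcal B$ be the set of $\beta=(c,\alpha)\in V_\Sigma\times K_0^\times$ with every
component $c_i$ nonzero, and put $Q(\beta)=Q(c)+\tr\alpha$. The map $u=c+x\mapsto(c,N_W(x))$ identifies the
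$T(\Q_p)$-orbits of regular vectors, in all the spaces $V_\Sigma\oplus W$ together, with $\mathcal B$. In terms of
\S\ref{ss:pairs},
\begin{equation}\label{residues}
Q(c_i)=\Res_{t=i}\frac b{dh},\qquad\alpha=\frac b{dh'}\in K_0.
\end{equation}
We regard $P$ and $\Orb$ as functions on $\mathcal B$. Fix a Haar measure $d\zeta$ on $T(\Q_p)$ giving rational
volumes to compact open subgroups. A family $\varphi=(\varphi_W)$ of Schwartz functions on the spaces
$V_\Sigma\oplus W$ has the orbital integral $O(\beta,\varphi)=\int\varphi_W(\zeta u)\,d\zeta$.

\begin{Def}
A function on $\mathcal B$ is \emph{spherical} if it equals $O(\cdot,\varphi)$ with every $\varphi_W$ spherical.
\end{Def}

For example, $\Orb$ is the orbital integral of
\begin{equation}\label{phi0}
\varphi^\circ_W=\sum_\Lambda\vol(T_\Lambda)^{-1}\mathbf 1_\Lambda.
\end{equation}
Here $\Lambda$ runs over the $g$-stable self-dual lattices modulo $T(\Q_p)$, and $T_\Lambda$ is the stabilizer.
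The sum is finite, since every $g$-stable lattice lies within bounded distance of a lattice stable under the
maximal order of $\Q_p[g]$.

Let $I(s)$ be the principal series of $\SL_2(K_0)$ obtained by normalized induction from $\chi_K|\cdot|^s$. For
$\Phi\in S(V_\Sigma)\otimes I(s)$ define
$$
\Wh(\beta,\Phi)=C\int_{K_0}\Phi\Big(c,\begin{pmatrix}0&-1\\1&x\end{pmatrix}\Big)\psi(-\tr\alpha x)\,dx,
$$
with a nonzero constant $C$ fixed in (b) below. The integral stabilizes, and is holomorphic in holomorphic
families. We use the following standard facts \cite[\S1]{JL}, \cite{KY}.
\begin{enumerate}
\item Let $\omega_W$ be the Weil representation of $\SL_2(K_0)$ on $S(W)$. The Siegel-Weil map
$$
\varphi\mapsto\Phi_\varphi,\qquad\Phi_\varphi(c,k)=\sum_W\big(\omega_W(k)\varphi_W(c,\cdot)\big)(0),
$$
is an $\SL_2(\Z_p)$-equivariant surjection onto $S(V_\Sigma)\otimes I(0)$.
\item For a suitable $C$ we have $\Wh(\beta,\Phi_\varphi)=\pm O(\beta,\varphi)$, where the sign is the Weil index
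of the space $V_\Sigma\oplus W$ in which $\beta$ occurs.
\item An element of $S(V_\Sigma)\otimes I(0)$ is determined by its Whittaker function. Indeed the latter is the
Fourier transform of its restriction to the big cell, which is square integrable in $x$.
\end{enumerate}
By (a) and (b), the Whittaker function of an $\SL_2(\Z_p)$-invariant element of $S(V_\Sigma)\otimes I(0)$ is
spherical.

\section{The fundamental lemma}

The goal of this section is to realize $P(p^{-s})$ as the Whittaker function of an $\SL_2(\Z_p)$-invariant
section. When $g$ has no eigenvalue $\pm1$ this only requires a computation of signs. Each such eigenvalue
introduces a weight which varies with $u$, and we must show that it is its own Fourier transform up to a scalar.
This is done in \S\ref{ss:fourier} and \S\ref{ss:selfdual}. Theorem \ref{ThmA} then follows by induction.

\subsection{A Fourier identity}\label{ss:fourier}

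\begin{Prop}\label{Prop:fourier}
Let $H$ be an oriented finite module. Let $z=\epsilon p^k$, with $\epsilon$ a unit, $k\ge0$, and
$k\equiv\len H\pmod2$. For $x\in H$ orient the extension $N_x=(H\oplus\Z_pe_0)/(x+ze_0)$ of $\Z_p/(z)$ by $H$
using $\ori{e_0}o_H$. Then
$$
w(N_x)=\sum_{\varphi\in H^\vee,\ z\varphi=0}\psi(\varphi(x))\,w(\ker\varphi)\,G(-\epsilon p^{-j(\varphi)}).
$$
\end{Prop}

\begin{proof}
Multiplying $(x,z)$ by a unit changes neither side, so assume $\epsilon=-1$. Write
$H=\bigoplus_{i=1}^r(\Z/p^{\nu_i})e_i$ with $\nu_1\ge\dots\ge\nu_r>0$. Both sides change sign with $o_H$, so assume
$o_H=\ori{e_1}\cdots\ori{e_r}$. Let $\tau$ be the number of odd $\nu_i$. All congruences below are modulo $2$.

\emph{Step 1: the values of the weights.} Put $s_{r+1}=\nu_{r+1}=0$. A \emph{profile} is an $s\in\Z^r$ with
$$
s_1\le k,\qquad0\le s_i-s_{i+1}\le\nu_i-\nu_{i+1}\quad(1\le i\le r).
$$
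Write $|s|=\sum s_i$ and $H_s=\bigoplus\Z_pp^{s_i}e_i$. The largest profile with $x=\sum x_ie_i\in H_s$, and the
smallest with $\varphi(H_s)=0$, are
\begin{align*}
s(x)_i&=\min_l\{k,\ \nu_i,\ \ord(x_l)+\max(0,\nu_i-\nu_l)\},\\
s(\varphi)_i&=\max_l\{j(\varphi|_{\Z_pe_l})-\max(0,\nu_l-\nu_i)\}.
\end{align*}

Let $s=s(x)$. The formula shows that by transvections, and by adding elements of $p^kH$, we can make every $x_i$ a
unit multiple of $p^{s_i}$ without altering the coordinates which already are. Neither operation changes the
oriented module $N_x$. Suppose first that $x=\sum p^{s_i}e_i$, and put $s_0=k$. Apply Lemma \ref{Lem:stairs}, with
indices $0,\dots,r$, to the lengths $\lambda_i=\nu_{i+1}+s_i-s_{i+1}$. The kernel there is $H$, and $p^k$ times
the first generator is $x$, so the module there is $N_x$. It is even if and only if
\begin{equation}\label{parityA}
s_i-s_{i+1}\equiv\nu_{i+1}\qquad(1\le i\le r),
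\end{equation}
and its canonical orientation is then $o_H\ori{e_0}=(-1)^\tau\ori{e_0}o_H$. Also
$\len\wedge^2N_x=\len\wedge^2H+|s|$. If (\ref{parityA}) holds and $\nu_i$ is odd, then increasing $s_i$ by one
gives a profile, so the original $x_i$ had valuation exactly $s_i$. Rescaling the $e_i$ we find
$$
w(N_x)=\chi(-1)^\tau|\wedge^2H|^{1/2}\mathbf A(x),\qquad
\mathbf A(x)=p^{|s|/2}\prod_{\nu_i\text{ odd}}\chi(x_i/p^{s_i}),
$$
with $\mathbf A(x)=0$ if $s=s(x)$ fails (\ref{parityA}).

Similarly let $s=s(\varphi)$, so that $j(\varphi)=s_1$. Transvections make every $\varphi(e_i)$ a unit multiple of
$p^{-s_i}$. By Lemma \ref{Lem:stairs} the kernel is even if and only if
\begin{equation}\label{parityB}
s_i-s_{i+1}\equiv\nu_i\qquad(1\le i\le r).
\end{equation}
In that case $s_1\equiv\tau$, and decreasing $s_i$ by one gives a profile whenever $\nu_i$ is odd. Moreover
$\len\wedge^2\ker\varphi=\len\wedge^2H-|s|+s_1$. Reversing the order of the $\ori{e_i}$ introduces
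$(-1)^{\tau(\tau-1)/2}$, so by (\ref{gauss})
$$
w(\ker\varphi)G(p^{-j(\varphi)})=\gamma^{\tau(\tau-1)+\tau^2}|\wedge^2H|^{1/2}\mathbf B(\varphi),\qquad
\mathbf B(\varphi)=p^{-|s|/2}\prod_{\nu_i\text{ odd}}\chi(p^{s_i}\varphi(e_i)),
$$
with $\mathbf B(\varphi)=0$ if (\ref{parityB}) fails or $p^k\varphi\ne0$. As $\gamma^{2\tau^2}=\chi(-1)^\tau$, it
remains to prove
\begin{equation}\label{AB}
\sum_\varphi\psi(\varphi(x))\mathbf B(\varphi)=\gamma^\tau\mathbf A(x).
\end{equation}

\emph{Step 2: the Fourier transform.} If an odd length is repeated then $\mathbf A=\mathbf B=0$. Otherwise collect
equal lengths and renumber, so that $H=\bigoplus H_i$ with $H_i$ free of rank $m_i$ over $\Z/p^{\nu_i}$ and
$\nu_1>\dots>\nu_r$. Now $|s|=\sum m_is_i$, while the definition of a profile and the parity conditions keep their
form. Call $i$ even or odd according to the parity of $\nu_i$. Call $i$ \emph{raisable} (resp.\ \emph{lowerable})
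for $s$ if adding $1$ (resp.\ $-1$) to $s_i$ gives a profile.

Let $s\le s'$ be distinct profiles. Among the indices with $s_i<s_i'$, one minimizing $2s_i-\nu_i$ is raisable for
$s$, and one maximizing $2s_i'-\nu_i$ is lowerable for $s'$. Hence $s(x)=s$ if and only if $x\in H_s$ and
$x_i\notin p^{s_i+1}H_i$ for all raisable $i$. There is a dual description of $s(\varphi)$.

On $H_i$ let $\mathbf 1_a$ be the indicator of $p^aH_i$, and on $H_i^\vee$ let $\mathbf 1_a^*$ be the indicator of
its annihilator. For odd $i$ let $\chi_a(x_i)=\chi(x_i/p^a)$ and $\chi_a^*(\varphi)=\chi(p^a\varphi(e_i))$, each
taken to be zero unless the argument of $\chi$ is a unit. By inclusion and exclusion,
\begin{align*}
\mathbf A&=\sum_{(s,S)}(-1)^{|S|}p^{|s|/2}\prod_{i\in S}\mathbf 1_{s_i+1}
\prod_{i\text{ even},\,i\notin S}\mathbf 1_{s_i}\prod_{i\text{ odd}}\chi_{s_i},\\
\mathbf B&=\sum_{(s',S)}(-1)^{|S|}p^{-|s'|/2}\prod_{i\in S}\mathbf 1^*_{s'_i-1}
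\prod_{i\text{ even},\,i\notin S}\mathbf 1^*_{s'_i}\prod_{i\text{ odd}}\chi^*_{s'_i}.
\end{align*}
In the first sum $s$ is a profile satisfying (\ref{parityA}) and $S$ is a set of even raisable indices. In the
second $s'$ is a profile satisfying (\ref{parityB}) and $S$ is a set of even lowerable indices.

Given $S$, put $\theta_i=2$ for $i\in S$, $\theta_i=1$ for odd $i$, and $\theta_i=0$ otherwise. The substitution
$s'=s+\theta$ matches the two parity conditions. Granting these, the remaining conditions on $(s,S)$, and those on
$(s',S)$, are both equivalent to
$$
s_1+\theta_1\le k,\qquad\theta_{i+1}\le s_i-s_{i+1}\le\nu_i-\nu_{i+1}-\theta_i\quad(1\le i\le r).
$$
So the terms of the two sums correspond. The Fourier transform takes $\mathbf 1_a^*$ to $p^{m_ia}\mathbf 1_a$ and
$\chi_a^*$ to $\gamma p^{a-1/2}\chi_{a-1}$. It therefore takes the term $(s',S)$ to $\gamma^\tau$ times the term
$(s,S)$, which proves (\ref{AB}).
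\end{proof}

\subsection{A self-dual function}\label{ss:selfdual}

Let $N$ be an oriented finite module, and let $D$ be a quadratic line whose nonzero values have valuation
congruent to $\len N$ modulo $2$. For $\xi\in N^\vee$ put
$$
E_\xi=\{(r,y)\in N\times\Q_p:\xi(r)=y\bmod\Z_p\}=\ker\xi\oplus\Z_pe,
$$
where $e$ is any element with second coordinate $p^{-j(\xi)}$. For nonzero $c\in D$ and $v\in N$ define
$$
\phi_N(c,v,\xi)=w\big(E_\xi/\Z_p(v,Q(c))\big)
$$
if $(v,Q(c))\in E_\xi$, using the orientation $\ori e\,o_{\ker\xi}$. Otherwise put $\phi_N(c,v,\xi)=0$. Give
$D\times N\times N^\vee$ the $\Q_p/\Z_p$-valued quadratic form $Q(c)-\xi(v)$, so that $\phi_N$ is supported on its
zero set.

\begin{Prop}\label{Prop:selfdual}
The function $\phi_N$ extends to a Schwartz function on $D\times N\times N^\vee$, and its Fourier transform is a
scalar multiple of itself.
\end{Prop}

\begin{proof}
Let $\epsilon$ be the unit part of a nonzero value of $Q$ on $D$. Given $\xi_1,\xi_2\in N^\vee$, let
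$I\subset(\Q_p/\Z_p)^2$ be the image of $(\xi_1,\xi_2)$. Put
$$
a=j(\xi_1),\quad a'=j(\xi_2),\quad j=j(\xi_2|_{\ker\xi_1}),\quad j'=j(\xi_1|_{\ker\xi_2}),\quad k=a-j'=a'-j.
$$
Then $I$ contains an element $(p^{-a},\epsilon'p^{-a'})$ with $\epsilon'$ a unit. Set $\mu=\epsilon'p^{a-a'}$ and
$$
\Xi(\xi_1,\xi_2;c)=w\big(\ker(\xi_2|_{\ker\xi_1})\big)\,p^{-a}\,G(-\epsilon p^{-j})\,
\mathbf 1\big[Q(c)\in p^{j-a}\Z_p\big]\,\psi(-\mu Q(c)).
$$
This does not depend on the choice of $\epsilon'$. We claim that
\begin{equation}\label{expansion}
\phi_N(c,v,\xi_1)=\sum_{\xi_2\in N^\vee}\psi(\xi_2(v))\,\Xi(\xi_1,\xi_2;c).
\end{equation}
Replacing $\xi_2$ by $\xi_2+y\xi_1$ multiplies a term by $\psi(y(\xi_1(v)-Q(c)))$. So the sum vanishes unless
$(v,Q(c))\in E_{\xi_1}$, and in that case its terms depend only on $\varphi=\xi_2|_{\ker\xi_1}$. Write
$(v,Q(c))=x+ze$ with $x\in\ker\xi_1$ and $z=p^aQ(c)$. The indicator says that $z\varphi=0$, and
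$\xi_2(v)-\mu Q(c)=\varphi(x)$. Thus (\ref{expansion}) is Proposition \ref{Prop:fourier} for $H=\ker\xi_1$. It
provides the Schwartz extension.

By (\ref{expansion}) it suffices to show that the Fourier transform of $\Xi(\xi_1,\xi_2;\cdot)$ on $D$ is
$C_0\,\Xi(\xi_2,-\xi_1;\cdot)$, with $C_0$ independent of $(\xi_1,\xi_2)$. We may assume that
$\ker\xi_1\cap\ker\xi_2$ is even, so $\len I=j+j'+k\equiv\len N\pmod2$. Completing the square shows that the
transform is a multiple of
$$
\mathbf 1\big[Q(c)\in p^{j'-a'}\Z_p\big]\,\psi(Q(c)/\mu),
$$
and so is $\Xi(\xi_2,-\xi_1;c)$. We compare their values at $c=0$. Up to a positive constant depending only on $D$,
$$
\int_{Q(c)\in p^{j-a}\Z_p}\psi(-\mu Q(c))\,dc=p^{(a-j)/2}G(-\epsilon\epsilon'p^{-k}).
$$
The powers of $p$ in the two values are then $p^{-a-j/2+(a-j)/2-k/2}$ and $p^{-a'-j'/2}$, which are equal.

It remains to compare the signs. Put $o_1=\ori{(p^{-j'},0)}$ and $o_2=\ori{(0,p^{-j})}$. The quotient of $I$ by
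these two cyclic groups is cyclic of length $k$, with orientation $o_3=\ori{(p^{-a},\epsilon'p^{-a'})}$. The
orientations of $I$ used to orient the common kernel are $o_1o_3o_2$ for $(\xi_1,\xi_2)$, and
$(\epsilon')^k(-1)^{j'}o_2o_3o_1$ for $(\xi_2,-\xi_1)$. The ratio of the two weights is therefore
$$
\chi(\epsilon')^k\chi(-1)^{j'+jj'+jk+j'k}.
$$
Put $\gamma_1=\chi(-\epsilon)\gamma$. By (\ref{gauss}) the three Gauss integrals contribute the phase
$\chi(\epsilon')^k\gamma_1^{j^2+k^2-j'^2}$. Since $\gamma_1^2=\chi(-1)$, the product is
$\gamma_1^{(j+j'+k)^2}=\gamma_1^{(\len N)^2}$. This is independent of $(\xi_1,\xi_2)$.
\end{proof}

\subsection{The polynomial as a Whittaker function}

Return to the setting of \S\ref{ss:whittaker}, and put $R=A/(h)\subset K_0$. Let $\vartheta=t-i$. For
$R$-lattices $\Lambda\subset\Lambda'$ in $K_0$, say that orientations $o$ of $\Lambda/\vartheta\Lambda$ and $o'$ of
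$\Lambda'/\vartheta\Lambda'$ \emph{correspond} if
$$
o\cdot\varepsilon=o'\cdot\vartheta\varepsilon\quad\text{in }\det(\Lambda'/\vartheta\Lambda)
$$
for a generator $\varepsilon$ of $\det(\Lambda'/\Lambda)$. This relation is transitive, and is compatible with
direct sums and with multiplication by $K_0^\times$. (In checking the first two properties each commutation sign
occurs twice.) Starting from the orientation $\ori1$ of $R/\vartheta R$, we obtain an orientation of
$\Lambda_i=\Lambda/(t-i)\Lambda$ for every $R$-lattice $\Lambda$. For $\Lambda=J/(h)$ it is the one given by
(\ref{rule}) with $a=h$.

\begin{Lem}\label{Lem:hilbert}
For $z\in K_0^\times$, multiplication $z:\Lambda_i\to(z\Lambda)_i$ preserves orientations if and only if
$(z,t-i)_{K_0}=1$.
\end{Lem}

\begin{proof}
The discrepancy is independent of $\Lambda$ and multiplicative in $z$. We may thus take $\Lambda$ to be the
maximal order, and reduce to the case where $K_0$ is a field. Let $f$ be its residue degree, let $\mathrm{Nm}$ be
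the norm from its residue field, and write $\vartheta=\epsilon\pi^e$ with $\pi$ a uniformizer. For a unit $z$ the
discrepancy is $\mathrm{Nm}(z)^e$. For $z=\pi$ it is $(-1)^{ef}\mathrm{Nm}(\epsilon)$, the sign arising from moving
$\pi^e\Lambda/\pi^{e+1}\Lambda$ past $\Lambda/\pi^e\Lambda$. Applying $\chi$ gives the tame formula for the
Hilbert symbol.
\end{proof}

Give $V_\Sigma\oplus K_0^2$ the quadratic form $Q(c)+\tr(xy)$. For an $R$-lattice $\Lambda$, with trace dual
$\Lambda^*$, define a function $\phi_\Lambda(c,x,y)$ supported on $x\in d^{-1}\Lambda^*$ and $y\in\Lambda$ as
follows. The character $-\tr(x\,\cdot)$ of $\Lambda/d\Lambda=\bigoplus_{i\in\Sigma}\Lambda_i$ has components
$\xi_i$, and we put
$$
\phi_\Lambda(c,x,y)=\prod_{i\notin\Sigma}w(\Lambda_i)\prod_{i\in\Sigma}\phi_{\Lambda_i}(c_i,y,\xi_i).
$$
Here $\phi_{\Lambda_i}$ is formed with $D=V_i$, and is zero if the parity hypothesis of \S\ref{ss:selfdual} fails.
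The function $\phi_\Lambda$ is spherical by Proposition \ref{Prop:selfdual}. By Lemma \ref{Lem:hilbert},
\begin{equation}\label{equivariance}
\phi_{z\Lambda}(c,x,y)=\chi_K(z)\,\phi_\Lambda(c,zx,y/z).
\end{equation}

\begin{Lem}\label{Lem:unfold}
Put $x_0=1/(dh')\in K_0^\times$ and normalize $\vol(R)=1$. With a sign independent of $\beta=(c,\alpha)$,
$$
P(\beta;p^{-s})=\pm\sum_\Lambda\phi_\Lambda(c,x_0,\alpha/x_0)\vol(\Lambda)^s.
$$
\end{Lem}

\begin{proof}
The condition $x_0\in d^{-1}\Lambda^*$ says that $\Lambda\subset R$, so $\Lambda=J/(h)$ for an ideal $J\ni h$.
By (\ref{residues}), $\alpha/x_0$ is the image of $b$ in $K_0$. For $i\in\Sigma$ put
$\rho_i(r)=\Res_{t=i}\,r/(dh)$. Since $\Res\,r/(dh)\in\Z_p$ for $r\in A$, the character $\xi_i$ is $\rho_i$
modulo $\Z_p$. Also $\rho_i(b)=Q(c_i)$ and $\rho_i(h)=\pm1$.

If the term indexed by $\Lambda$ is nonzero, then $b=r+hr'$ with $r\in J$ and $\deg r'<\deg d$, and
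$\rho_i(b)\equiv\rho_i(r)$ modulo $\Z_p$ for $i\in\Sigma$. This forces $r'\in A$. So the pair is integral and
$J\supset(h,b)=\mathfrak b$.

Fix such a $J$. If $i\notin\Sigma$ then $\Lambda_i=N_i(J)$ as oriented modules. If $i\in\Sigma$, put
$E=J/\vartheta J$. The map $r\mapsto(r,\rho_i(r))$ identifies $E$ with $E_{\xi_i}$, and
$$
E/\Z_ph=\Lambda_i,\qquad E/\Z_pb=N_i(J).
$$
So $\phi_{\Lambda_i}(c_i,b,\xi_i)=\pm w(N_i(J))$, and we must show that the sign is constant. Write
$E=H\oplus\Z_pe$, where $H=\ker\xi_i$ is the torsion and $e(i)$ is a power of $p$. For $a\in\{h,b\}$ the two
filtrations of $A/(\vartheta J+Aa)$ have a common refinement with graded pieces
$$
H,\qquad E/(H+\Z_pa),\qquad B'=(\vartheta A+J)/J,\qquad B''=A/(\vartheta A+J),
$$
of which only the second depends on $a$. Write $\varepsilon=\varepsilon'\ori1_{B''}$ and
$\vartheta\varepsilon=o'\varepsilon'$, with $\varepsilon'\in\det B'$ and $o'\in\det H$. Then (\ref{rule}) reads
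$$
o\,\varepsilon'\ori1_{B''}=\ori e\ori1_{B''}\,o'\varepsilon'.
$$
Hence both $\Lambda_i$ and $N_i(J)$ have orientation $\ori e\,o_H$, for one and the same $o_H=\pm o'$. The generator
used in \S\ref{ss:selfdual} differs from $e$ by the unit part $\epsilon_0$ of $\rho_i(1)$. When $N_i(J)$ is even
the sign is thus $\chi(\epsilon_0)^{\len\Lambda_i}$. As $\len\Lambda_i=\ord h(i)$, it depends on neither $J$ nor
$\beta$.
\end{proof}

\begin{Prop}\label{Prop:section}
There is a family of $\SL_2(\Z_p)$-invariant vectors $\Phi_s\in S(V_\Sigma)\otimes I(s)$, holomorphic for
$\mathrm{Re}(s)>-1$, such that $\Wh(\beta,\Phi_s)=P(\beta;p^{-s})$.
\end{Prop}

\begin{proof}
There are finitely many $R$-lattices modulo $K_0^\times$. By Lemma \ref{Lem:unfold} and (\ref{equivariance}),
$$
P(\beta;p^{-s})=\int_{K_0^\times}\phi_s(c,z,\alpha/z)\chi_K(z)|z|^s\,d^\times z,
$$
where $\phi_s$ is a finite combination of the $\phi_\Lambda$ with entire coefficients. Let $\tilde\phi_s$ be its
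Fourier transform in the last variable. This transform converts the Weil representation on $S(K_0^2)$ into right
translation on row vectors. Hence
$$
\Phi_s(c,k)=C^{-1}\int_{K_0^\times}\tilde\phi_s(c,(0,z)k)\chi_K(z)|z|^{s+1}\,d^\times z
$$
is an invariant section, and Fourier inversion gives its Whittaker function.
\end{proof}

\subsection{The value at $X=1$}

\begin{Prop}\label{Prop:FL}
If the discriminant of $V$ has even valuation then $P(g,u;1)=\Orb(g,u)$ for all regular pairs.
\end{Prop}

\begin{proof}
Use induction on $n$; for $n=0$ both sides are $1$. Both sides vanish unless the pair is integral, and by local
constancy we may assume that $g$ is separable. By Proposition \ref{Prop:section} the difference
$F(u)=P(g,u;1)-\Orb(g,u)$ is the orbital integral of a spherical function on $V$. The matrix coefficients of
$S(V)$ are integrable over $T(\Q_p)$, so $F$ is locally integrable, and it is $\SL_2(\Z_p)$-invariant as a
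distribution.

By Lemma \ref{Lem:reduction} and induction, $F$ is supported on $\{Q\in p\Z_p\}$. So it is also fixed by
$\left(\begin{smallmatrix}1&1/p\\0&1\end{smallmatrix}\right)$. This matrix and $\SL_2(\Z_p)$ generate
$\SL_2(\Q_p)$. Hence every upper unipotent matrix fixes $F$ up to sign, and therefore fixes it, being a square.
Thus $F$ is supported on the null set $\{Q=0\}$. As $F$ is locally constant on the regular vectors, it is zero.
\end{proof}

Let $\Phi^\circ_s$ be the standard extension of the Siegel-Weil section of (\ref{phi0}), the one whose restriction
to $\SL_2(\co_{K_0})$ is independent of $s$. Define
$$
\partial\!\Wh(\beta)=\frac1{\log p}\,\frac d{ds}\Wh(\beta,\Phi_s^\circ)\Big|_{s=0}.
$$

\begin{Cor}\label{Cor:derivative}
The function $\partial\!\Wh(\beta)+P'(\beta;1)$ is spherical.
\end{Cor}

\begin{proof}
By Proposition \ref{Prop:FL} the sections $\Phi_0^\circ$ and $\Phi_0$ have the same Whittaker function, and so are
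equal. The limit of $(\Phi_s^\circ-\Phi_s)/(s\log p)$ as $s\to0$ is an invariant element of
$S(V_\Sigma)\otimes I(0)$ with the stated Whittaker function.
\end{proof}

\section{Vertical components}

In this section we show that $\Int$ shares the formal properties of $P$: it is locally constant, and is unchanged
by reduction. We then prove that the vertical part of the fixed locus contributes a spherical function.

\subsection{Rapoport-Zink spaces}\label{ss:rz}

Fix a self-dual quadratic $\Z_p$-lattice $U$ such that $\VV^\sharp=U[1/p]\oplus\VV$ has odd dimension at least
$5$. Let $\MM^\sharp$ be the quotient by $p^\Z$ of its $\GSpin$ Rapoport-Zink space over $\breve\Z_p$. The group
$\SO(\VV^\sharp)$ acts on $\MM^\sharp$, and we extend the action to $\mathrm O(\VV^\sharp)$ by letting $-1$ act
trivially. Let $\MM\subset\MM^\sharp$ be the locus on which the elements of $U$ are endomorphisms, and let
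$g\in\mathrm O(\VV)$ act on $\MM$ through $1\oplus g$. For $n\ge3$ this is the space attached to $\VV$ itself,
with its usual action of $\SO(\VV)$. For $n=2$ it is our definition.

We use the following facts; see \cite{HP,MP} and \cite[\S4]{LZ}.
\begin{enumerate}
\item $\MM$ is formally smooth of relative dimension $n-2$. It carries a self-dual $F$-crystal of rank $n$, whose
Hodge filtration is given by an isotropic line $\omega$. The tangent bundle is
$\Hom(\omega,\omega^\perp/\omega)$. A point of $\MM(\F)$ is determined by its crystal, a self-dual lattice in
$\VV\otimes\breve\Z_p$. All of this is equivariant.
\item For $u\ne0$ the locus $\ZZ(u)$ is a Cartier divisor, and $g\ZZ(u)=\ZZ(gu)$. The obstruction to deforming $u$
identifies its conormal bundle with $\omega$ (see also \cite{HM}). The intersection $\ZZ(L)$ of the divisors
indexed by a subset $L$ depends only on the $\Z_p$-span of $L$, and is empty unless $Q$ is integral on this span.
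If $L$ is a lattice of full rank, then $\ZZ(L)$ is a proper scheme killed by a power of $p$.
\item $\MM_{\mathrm{red}}$ is a locally finite union of projective varieties, on which $\omega$ is ample. They
are indexed by the vertex lattices, those $\Lambda\subset\VV$ with
$p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. Each point lies on a unique smallest one.
\end{enumerate}

We also need the local modularity theorem of \cite[\S\S6--7]{LZ}. It is obtained there by an explicit computation
for the projective lines attached to vertex lattices, together with the theorem that these lines span the classes
of curves on each variety in (c).

\begin{Thm}[Li, Zhang]\label{Thm:LZ}
For a complete curve $C\subset\MM_{\mathrm{red}}$, the function $u\mapsto\deg\co(\ZZ(u))|_C$ extends to a
spherical Schwartz function on $\VV$.
\end{Thm}

\begin{Lem}\label{Lem:reflection}
If $r\in\VV^\sharp$ has unit norm, then $\sigma_r$ acts trivially on the divisor $\ZZ(r)$ of $\MM^\sharp$. In
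particular $-1\in\mathrm O(\VV)$ acts trivially on $\MM$.
\end{Lem}

\begin{proof}
The reflection preserves every self-dual lattice containing $r$, and so fixes the points of $\ZZ(r)$. It acts
trivially on the tangent spaces $\Hom(\omega,(\omega^\perp\cap r^\perp)/\omega)$. As its order is prime to $p$, it
acts trivially on the complete local rings of $\ZZ(r)$. Finally $-1_\VV$ acts as $-1_U$ does, and the latter is a
product of reflections in vectors of $U$ of unit norm.
\end{proof}

\subsection{Intersection numbers}

Let $(g,u)$ be a regular pair on $\VV$. Every $g^iu$ deforms over $\MM^g\cap\ZZ(u)$. So this intersection is empty
unless the pair is integral, and it equals the proper scheme $\MM^g\cap\ZZ(L)$. In particular $\Int(g,u)$ is
finite.

Recall the specialization to the normal cone. Suppose that $Y_1$ is regularly immersed with conormal bundle
$\mathcal E$, and that $\mathcal I\subset\co_{Y_2}$ is the ideal of $Y_1\cap Y_2$. The spectral sequence of the
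$\mathcal I$-adic filtration gives
\begin{equation}\label{cone}
[\co_{Y_1}\otimes^{\mathbb L}\co_{Y_2}]=\sum_{k\ge0}\sum_i(-1)^i
\big[\wedge^i\mathcal E\otimes\mathcal I^{k-i}/\mathcal I^{k-i+1}\big]
\end{equation}
in the Grothendieck group of coherent sheaves on $Y_1\cap Y_2$, if this is noetherian. The inner sum is the class
of a graded piece of a Koszul complex, and vanishes for large $k$.

\begin{Lem}\label{Lem:constant}
The function $\Int$ is constant near any integral regular pair.
\end{Lem}

\begin{proof}
(For a general result of this type see \cite{Mi}.) Apply (\ref{cone}) with $Y_1=\ZZ(u)$ and
$Y_2=\mathrm{graph}(g)\iso\MM$. Here $[\mathcal E]=[\Omega_\MM]+[\omega]$, so $\Int(g,u)$ depends only on the closed
subscheme $\MM^g\cap\ZZ(L)$ of $\MM$. A nearby pair $(g_1,u_1)$ has the same $L$. Moreover $g_1g^{-1}$ lifts to an
element of $\GSpin(\VV)$ which is a unit in the Clifford algebra of $L$. This element is an automorphism of the
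universal Barsotti-Tate group over $\ZZ(L)$, and so acts trivially on $\ZZ(L)$.
\end{proof}

\begin{Prop}\label{Prop:reduction}
If $(g,u)$ is integral and $Q(u)$ is a unit, then $\Int(g,u)=\Int(g',u')$.
\end{Prop}

\begin{proof}
Changing the sign of $g$ is harmless by Lemma \ref{Lem:reflection}. Let $\MM'=\ZZ(u)$, which is the space attached
to $u^\perp$ and the lattice $U\oplus\Z_pu$. As $g=\sigma_rg'$, the number $\Int(g,u)$ is the Euler characteristic
of the derived pullback of the diagonal along
$$
\MM'\xrightarrow{\ x\mapsto(x,g'x)\ }\MM'\times\MM'\xrightarrow{\ (x,y)\mapsto(\sigma_rx,y)\ }\MM\times\MM.
$$
If $x\in\MM'$, then $\sigma_rx\in\MM'$ exactly when $x$ lies on $\ZZ(u)\cap\ZZ(u+r)$. This is the divisor
$\ZZ(u')$ of $\MM'$, and $\sigma_rx=x$ on it by Lemma \ref{Lem:reflection}. The preimage of the diagonal under the
second map is therefore $\ZZ(u')$, embedded diagonally. It has the expected codimension $n-2$, so there are no
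higher Tor sheaves. Pulling back along the first map gives $\Int(g',u')$.
\end{proof}

\subsection{The fixed locus}

Let $g$ be as in \S\ref{ss:whittaker}, with $V=\VV$. For $y\in\MM(\bar\co)$ let $v_y(u)$ be the valuation at $y$ of
a local equation of $\ZZ(u)$. For regular $(g,u)$ define
$$
\Hor(g,u)=\sum_{y\in\MM^g(\bar\co)}v_y(u).
$$
We regard $\Int$ and $\Hor$ as functions on $\mathcal B$, equal to zero on the spaces $V_\Sigma\oplus W$ which are
not isomorphic to $\VV$.

\begin{Prop}\label{Prop:vertical}
The sum defining $\Hor$ is finite, and $\Int-\Hor$ is spherical.
\end{Prop}

\begin{proof}
We first show that $\MM^g\otimes\F$ is a scheme. If not, there is an arc $\mathrm{Spf}\,\F[[x]]\to\MM^g$ which does
not factor through $\MM_{\mathrm{red}}$. The algebra $\Q_p[g]$ acts on the $F$-isocrystal over $\F[[x]]$, and each
of its field factors cuts out a summand of rank one over that field. Such a summand is isoclinic at each point, and
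its slope is constant because it is determined by the top exterior power. So the generic point of the arc is
supersingular. By the uniformization theorem \cite{HP}, $\MM_{\mathrm{red}}$ is the reduced preimage of the
supersingular locus of a Shimura variety, and we have a contradiction.

A fixed point lies on the variety of a $g$-stable vertex lattice. As in \S\ref{ss:whittaker}, there are finitely
many of these modulo $T(\Q_p)$. Choose a discrete cocompact subgroup $\Gamma\subset T(\Q_p)$, small enough that
$\MM^g\to\Gamma\backslash\MM^g$ is a local isomorphism. The quotient is a proper $p$-adic formal scheme with the
ample bundle $\omega$. It is thus the completion of a projective $\breve\Z_p$-scheme $Y$.

At $y\in\MM^g(\bar\co)$ the line $\omega$ becomes, after inverting $p$, an isotropic eigenline of $g$. The
eigenvalues of $g$ are distinct, so $g$ has no fixed vector in $\Hom(\omega,\omega^\perp/\omega)$. Hence the
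generic fiber of $Y$ is finite and reduced, and the graph of $g$ meets the diagonal transversely there.

Let $\kappa$ be the class on $Y$ of the derived intersection of the graph with the diagonal. By (\ref{cone}) it is
the pullback, along the zero section, of the normal cone of $\MM^g$ in $\MM$. By Grothendieck's existence theorem
this is an algebraic cone over $Y$. It has dimension $n-1$ and lies in a vector bundle of rank $n-2$. Every cycle
on a vector bundle is rationally equivalent to a pullback from the base \cite[\S1.9, \S20.1]{Fu}. So $\kappa$ is a
combination of structure sheaves of integral subschemes of dimension at most one, and each horizontal component
occurs once.

Pull this expression back to $\MM^g$ and intersect with $\ZZ(u)$. Closed points contribute nothing. The horizontal
components contribute $\Hor(g,u)$, a finite sum since $\MM^g\cap\ZZ(u)$ is quasi-compact. By Theorem
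\ref{Thm:LZ} the vertical curves contribute $\sum_{\zeta\in\Gamma}\varphi(\zeta u)$ with $\varphi$ spherical. As
$\Int-\Hor$ is $T(\Q_p)$-invariant, we may average over $T(\Q_p)/\Gamma$ and obtain an orbital integral. The same
argument applies to each $W$ with $V_\Sigma\oplus W\iso\VV$.
\end{proof}

\section{Horizontal components}

The horizontal components are the analogues of quasi-canonical lifts, but the numbers $v_y(u)$ are not known
individually. We instead place these components on a Shimura variety, where they form a cycle of CM points.
Evaluating Borcherds products on the cycle relates $\Hor$ to $\partial\!\Wh$, and this completes the induction.

\subsection{A cycle of CM points}\label{ss:cm}

In \S\ref{ss:cm} and \S\ref{ss:borcherds} we fix a positive definite quadratic space $V'$ over $\Q$ with
$V'\otimes\Q_p\iso\VV$, and a regular pair $(g,u_0)$ on $V'$ which is integral at $p$. We assume that $g$ is
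separable and that $h$ is irreducible of positive degree. The objects of \S\ref{ss:whittaker} are now defined over
$\Q$. Thus $V'=V_\Sigma\oplus W_0$, and $K$ is a CM field with maximal real subfield $K_0$. Give $T(\A^p)$ the Haar
measure for which $T(\Q)\backslash T(\A_f)$ has volume one. Choose a positive definite integral lattice $U_\Z$ with
$U_\Z\otimes\Z_p=U$, and put $Y=U_\Q\oplus V_\Sigma$. Extend $g$ by the identity on $U_\Q$.

Let $V^\sharp$ be the quadratic space with two negative directions which agrees with $Y\oplus W_0$ away from $p$
and $\infty$. It contains a self-dual lattice at $p$. Let $S$ be the integral canonical model of the Shimura
variety of $\SO(V^\sharp)$, with hyperspecial level at $p$ and infinite level away from $p$ \cite{MP}. A geometric
point $x$ has a Kuga-Satake abelian variety, with a positive definite space of special quasi-endomorphisms
$V(x)\subset V^\sharp(\A^p)$. A complex point also has a rational Hodge structure $H(x)\subset V^\sharp(\A^p)$,
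whose Hodge classes form $V(x)$, and a self-dual lattice $\Lambda(x)\subset H(x)\otimes\Q_p$.

For a supersingular base point $x_0$ fix an isometry $V(x_0)=Y\oplus W_0$. It identifies $V^\sharp(\A^p)$ with
$(Y\oplus W_0)(\A^p)$. The uniformization theorem \cite{HP}, taken modulo the center of $\GSpin$, identifies the
completion of $S$ along its supersingular locus with
\begin{equation}\label{unif}
\SO(V(x_0))\backslash\big(\MM^\sharp\times\SO(V^\sharp)(\A^p)\big).
\end{equation}

A \emph{neighbor} is a hermitian line $W$ over $K$ which is isomorphic to $W_0$ over $\A^p$. We choose one in each
isomorphism class, together with such an isomorphism. Call $W$ \emph{definite} if it is totally positive, and
\emph{indefinite} if it is negative at exactly one real place. By the Hasse-Minkowski theorem $Y\oplus W$ is then
isometric to $V(x_0)$ or to $V^\sharp$, respectively.

The isometry can be chosen to induce an automorphism of $V^\sharp(\A^p)$ of determinant one. As the dimension is
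odd, it suffices to see that all these rational spaces define the same $\Q$-line in $\det V^\sharp(\A^p)$. The line
is independent of $W$, since $\det W$ is trivialized by the Pfaffian of the alternating form $(x,\eta y)$. The
volume element of $V^\sharp$ is central in the Clifford algebra, so it is a quasi-endomorphism of the Kuga-Satake
variety at $x_0$. It is therefore a rational multiple of the volume element of $V(x_0)$.

\begin{Def}
Let $\mathcal C\subset S(\C)$ be the set of points $x$ such that $Y\subset V(x)$, $U\subset\Lambda(x)$, and $g$
preserves $H(x)$, its Hodge structure, and $\Lambda(x)$.
\end{Def}

The group $T(\A^p)$ acts on $\mathcal C$. Fix an isomorphism $\C\iso\bar\co[1/p]$. The points of $\mathcal C$ are
CM points, so each has a reduction $\bar x\in S(\F)$.

\begin{Lem}\label{Lem:cm}
\begin{enumerate}
\item The set $\mathcal C$ is stable under $\mathrm{Aut}(\C)$, and $V(x)=Y$ for $x\in\mathcal C$.
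\item Let $\mathrm{Lat}_W$ be the set of $g$-stable self-dual lattices in $(V_\Sigma\oplus W)\otimes\Q_p$. Then
$$
\mathcal C=\bigsqcup_{(W,\iota)}T(\Q)\backslash\big(\mathrm{Lat}_W\times T(\A^p)\big),
$$
where $W$ is an indefinite neighbor and $\iota:K\to\C$ lies above its negative place.
\item Let $\mathrm{Fix}_W$ be the set $\MM^g(\bar\co)$ formed for $(V_\Sigma\oplus W)\otimes\Q_p\iso\VV$. The
points of $\mathcal C$ with $V(\bar x)\ne Y$ form the set
$$
\bigsqcup_{W\text{ definite}}T(\Q)\backslash\big(\mathrm{Fix}_W\times T(\A^p)\big),
$$
and $V(\bar x)=\zeta^{-1}(Y\oplus W)$ for $x=[y,\zeta]$.
\end{enumerate}
\end{Lem}

\begin{proof}
The condition on $g$ says that $\det(g)g$ is induced by a prime-to-$p$ self-quasi-isogeny of the Kuga-Satake
variety lying in $\GSpin$. The other conditions concern special endomorphisms. All are preserved by
$\mathrm{Aut}(\C)$.

For $x\in\mathcal C$ the orthogonal complement of $Y$ in $H(x)$ is a hermitian line inside $W_0(\A^p)$. So it is
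$\zeta^{-1}W$ for a unique indefinite neighbor $W$ and a unique $\zeta\in T(\Q)\backslash T(\A^p)$. The Hodge
structure is given by an eigenline of $g$ at the negative place, that is, by $\iota$. As $K$ is a field, $W$ has
no nonzero Hodge classes. Also $\Lambda(x)=U\oplus\Lambda$ with $\Lambda\in\mathrm{Lat}_W$. By the complex
uniformization and the preceding remarks on determinants, all such data occur. This proves (a) and (b).

The space $V(\bar x)$ is $g$-stable and contains $Y$. If it is not $Y$ then it has full dimension, again because
$K$ is a field. So $\bar x$ is supersingular, and $V(\bar x)=\zeta^{-1}(Y\oplus W)$ for a definite neighbor $W$.
By (\ref{unif}) the points of $S(\bar\co)$ with this $V(\bar x)$ are parametrized by $y\in\MM^\sharp(\bar\co)$. By
the Serre-Tate theorem the conditions on $U$ and $g$ say that $y\in\mathrm{Fix}_W$. The condition on $V_\Sigma$
then follows from Grothendieck-Messing theory, since an isotropic eigenline of $g$ is orthogonal to $V_\Sigma$.
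\end{proof}

Give $\mathcal C$ the measure induced from $T(\A^p)$. For a small compact open subgroup $K_T\subset T(\A^p)$ the
set $\mathcal C/K_T$ is finite, and each of its points has the rational mass $\vol(K_T)$.

\subsection{Borcherds products}\label{ss:borcherds}

Choose a compact open subgroup $\mathcal L\subset V'(\A^p)$ on which $Q$ and $(u_0,\cdot)$ are integral. Take it so
small that, at two primes at least, every vector of $u_0+\mathcal L$ is regular. Put
$$
\varphi^p=\mathbf 1_{u_0+\mathcal L}+\mathbf 1_{-u_0+\mathcal L}.
$$
For a rational $\beta=(c,\alpha)$ with $\alpha$ totally positive, let $O^p(\beta)$ be the integral of $\varphi^p$
over the $T(\A^p)$-orbit with invariant $\beta$, or zero if there is no such orbit. If $O^p(\beta)\ne0$, then
$\beta$ comes from a regular vector of $V_\Sigma\oplus W$ for a definite neighbor $W$. For a function $F$ on
$\mathcal B$ with bounded support define
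$$
\theta[F]=\sum_\beta F(\beta)\,O^p(\beta)\,q^{Q(\beta)}.
$$
Each coefficient is a finite sum. Call a series \emph{modular} if it is the expansion of a meromorphic modular form
of weight $n/2$ and level prime to $p$. If $F=O(\cdot,\varphi)$ is spherical then $\theta[F]$ is modular. Indeed it
is the sum, over the definite neighbors $W$, of the theta series of $\varphi_W\otimes\varphi^p$ averaged over
$T(\Q)\backslash T(\A_f)$.

We need two results on regularized theta lifts. Let $V_\Z\subset V^\sharp$ be the lattice which is self-dual at
$p$ and is the sum of $U_\Z$ and $\mathcal L$ away from $p$. Let $f=\sum c(m)q^m$ be a weakly holomorphic form of
weight $2-\frac12\dim V^\sharp$ with values in $\C[V_\Z^\vee/V_\Z]$, and let $\Theta(f)$ be its regularized theta
lift.

\begin{Thm}[Howard, Madapusi Pera {\cite[Theorem A]{HM}}]\label{Thm:HM}
Suppose that $c(0,0)=0$ and that the coefficients of $f$ are sufficiently divisible integers. There is a rational
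function $\Psi$ on $S$, defined over $\Q$, with $-2\log|\Psi|=\Theta(f)$. Its divisor on the integral model is the
combination $\sum_{m>0,\,\mu}c(-m,\mu)\mathcal Z(m,\mu)$ of special divisors.
\end{Thm}

The cited theorem is stated on the $\GSpin$ Shimura variety, and we have taken a norm.

Next let $W$ be an indefinite neighbor and $\varphi\in S(W(\A_f))$. Let $E(s,\varphi)$ be the incoherent Hilbert
Eisenstein series of parallel weight one over $K_0$, formed from the standard Siegel-Weil section without any
normalizing $L$-factor. For totally positive $\alpha$ let $e(\alpha,\varphi)$ be the $\alpha$-th coefficient of
$E'(0,\varphi)$. Let $e(0,\varphi)$ be the non-logarithmic part of its constant term. For each $\iota:K\to\C$ there
is one indefinite neighbor which is negative at $\iota$ and agrees with $W$ over $\A_f$. It gives a family of CM
points $(\iota,\zeta)$, for $\zeta\in T(\Q)\backslash T(\A_f)$.

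\begin{Thm}[Bruinier, Kudla, Yang {\cite[Theorem 1.1]{BKY}}]\label{Thm:BKY}
If $f_1=\sum c_1(m)q^m$ is weakly holomorphic of weight $2-[K_0:\Q]$ with values in $S(W(\A_f))$, then
$$
\sum_{\iota:K\to\C}\int_{T(\Q)\backslash T(\A_f)}\Theta(f_1)(\iota,\zeta)\,d\zeta
=2\sum_{\alpha=0\text{ or }\alpha\gg0}e\big(\alpha,c_1(-\tr\alpha)\big).
$$
\end{Thm}

For $K_0=\Q$ this is due to Schofer \cite{Sc}; see also \cite{BY}.

\begin{Prop}\label{Prop:horizontal}
The series $\theta[\Hor-2\,\partial\!\Wh]$ is modular.
\end{Prop}

\begin{proof}
Let $\theta_U$ be the theta series of $U_\Z$, and let $\varphi^\sharp\in\Q[V_\Z^\vee/V_\Z]$ be the product of
$\varphi^p$ with the indicator of $U_\Z$. Consider the forms $f$ as above of the shape
$$
f=\sum_{m\ge0}a_m\varphi^\sharp q^{-m}+(\text{positive powers of }q).
$$
Let $\{F\}$ be the constant term of $(\sum a_mq^{-m})\cdot\theta_U\cdot\theta[F]$. We will show that
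\begin{equation}\label{relation}
\{\Hor\}=2\{\partial\!\Wh\}
\end{equation}
for all such $f$. This suffices. The coefficients of $\theta_U\cdot\theta[\Hor-2\,\partial\!\Wh]$ define a
functional on the polar parts $\sum a_m\varphi^\sharp q^{-m}$. By (\ref{relation}) it extends to a functional on
all polar parts which kills those of weakly holomorphic forms. By Borcherds' duality theorem
\cite[Theorem 3.1]{Bo} the extension is a holomorphic vector valued modular form. Its level is prime to $p$, and we
evaluate it on $\varphi^\sharp$ and divide by $\theta_U$.

By \cite{Mc} we may assume that $f$ has sufficiently divisible integer coefficients. Since $\varphi^\sharp$
vanishes on $Y$, Theorem \ref{Thm:HM} applies and $\Psi$ has no zero or pole on $\mathcal C$. By Lemma
\ref{Lem:cm}(a) the product of its values on $\mathcal C/K_T$ is a nonzero rational number. Therefore
$\int_{\mathcal C}\log|\Psi|$ is a rational combination of logarithms of primes, in which the coefficient of
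$\log p$ is $\int_{\mathcal C}\ord\Psi$. We compute this coefficient in two ways.

\emph{The $p$-adic computation.} If $V(\bar x)=Y$ then $\bar x$ is not on the divisor of $\Psi$. Otherwise
$x=[y,\zeta]$ as in Lemma \ref{Lem:cm}(c), and the definition of the special divisors gives
$$
\ord\Psi(x)=\sum_{r\in U_\Z}\ \sum_{u\in V_\Sigma\oplus W}a_{Q(r)+Q(u)}\,\varphi^p(\zeta^{-1}u)\,v_y(u).
$$
Here we have used that $U$ is self-dual and deforms over $\MM$. Consequently the divisor of $r+u$, for
$r\in U[1/p]$, meets $\MM$ in $\ZZ(u)$ if $r\in U$ and is disjoint from $\MM$ otherwise. Integrating and unfolding
gives $\int_{\mathcal C}\ord\Psi=\{\Hor\}$.

\emph{The archimedean computation.} At the points of $\mathcal C$ the Siegel theta function of $V^\sharp$ is the
product of those of $Y$ and $W$. So $\Theta(f)$ is the lift of the form $f_1$ obtained by pairing $f$ with the
holomorphic theta function of $Y$. Lemma \ref{Lem:cm}(b) and Theorem \ref{Thm:BKY} give
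\begin{equation}\label{arch}
\int_{\mathcal C}\log|\Psi|=-\sum_{W_p}\ \sum_{r\in U_\Z}\ \sum_{c\in V_\Sigma}\ \sum_\alpha
a_{Q(r)+Q(c)+\tr\alpha}\;e\big(\alpha,(\varphi^\circ_{W_p}\otimes\varphi^p)(c,\cdot)\big).
\end{equation}
Here $W_p$ runs over the $p$-adic hermitian lines for which $V_\Sigma\oplus W_p$ has a self-dual lattice. By the
product formula these are exactly the completions of the indefinite neighbors.

The terms with $\alpha=0$ vanish. Indeed, the constant term of $E(s,\varphi)$ is the sum of a multiple of
$\varphi(0)$ and an intertwining integral. At $s=0$ the normalized local factor of the latter at a prime $\ell$ is
a multiple of $\varphi_\ell(0)$. Our functions are sums of products which vanish at the origin at two primes, so
the constant term has a double zero.

For $\alpha\gg0$ the coefficient of $E(s,\varphi)$ is a product of local Whittaker functions, and one of the finite
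factors vanishes at $s=0$. By the Leibniz rule $e(\alpha,\varphi)=\sum_\ell e_\ell$, where in $e_\ell$ only the
factor at the prime $\ell$ is differentiated. If $e_p\ne0$ then $\alpha$ is represented by $W_0(\A^p)$, and hence
by a definite neighbor $W'$. For a Schwartz function $\varphi'$ on $(V_\Sigma\oplus W')\otimes\Q_p$, the
Siegel-Weil formula \cite{KY} says that the coherent Eisenstein series of $(\varphi'\otimes\varphi^p)(c,\cdot)$ at
$s=0$ is twice the theta integral. Its $\alpha$-th coefficient is thus
$$
2\,O(\beta,\varphi')\,O^p(\beta)=-2\Wh(\beta,\Phi_{\varphi'})\,O^p(\beta),
$$
since $\VV$ has Weil index $-1$. The factors away from $p$ are the same for the coherent and the incoherent series.
It follows that
$$
\sum_{W_p}e_p=-2\log p\cdot\partial\!\Wh(\beta)\,O^p(\beta).
$$
The same argument applies at any $\ell$. It shows that $e_\ell\in\Q\log\ell$, because the normalized local
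Whittaker function is a Laurent polynomial in $\ell^{-s}$ whose values at positive integers are rational
representation densities. So the coefficient of $\log p$ in (\ref{arch}) is $2\{\partial\!\Wh\}$. This proves
(\ref{relation}).
\end{proof}

\subsection{The derivative at $X=1$}

\begin{Lem}\label{Lem:vanishing}
A modular series all of whose exponents lie in $p\Z_{(p)}$ is zero.
\end{Lem}

\begin{proof}
Some power of the series is a meromorphic form of positive even weight on $\Gamma(N)$, with $p\nmid N$, and is
invariant under translation by $N/p$. The group generated by $\Gamma(N)$ and this translation contains an element of
trace $2+N^2/p$, so it contains $\Gamma(N)$ with infinite index. It is therefore not discrete in
$\SL_2(\mathbb R)$. The Lie algebra of its closure is normalized by $\Gamma(N)$, so the group is dense. A
meromorphic form of nonzero weight invariant under $\SL_2(\mathbb R)$ is zero.
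\end{proof}

\begin{Prop}\label{Prop:AFL}
Every regular pair on $\VV$ satisfies $\Int(g,u)=-2P'(g,u;1)$.
\end{Prop}

\begin{proof}
Put $F=\Int+2P'(1)$. We use induction on $n$, for all choices of $U$ at once. The function $F$ vanishes on pairs
which are not integral. It also vanishes whenever $Q(u)$ is a unit. For $n=2$ there are no such vectors, and for
$n>2$ this follows from Lemma \ref{Lem:reduction}, Proposition \ref{Prop:reduction}, and the induction hypothesis.

Now take any integral regular pair. By Lemma \ref{Lem:constant} we may replace it by a nearby one, and so assume
that $g$ is separable. Suppose first that $h=1$. Then $n=2$, and $g$ is a reflection whose two eigenlines have
norms of odd valuation. It stabilizes no self-dual lattice in $\VV\otimes\breve\Z_p$, so $\Int(g,u)=0$. Every
$N_0(J)$ has the odd length $\ord b(0)$, so $P=0$ as well.

If $\deg h>0$, use weak approximation to replace $h$ and $b$ by $p$-adically close rational polynomials. Choose
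them so that $h$ is irreducible with all its roots in the real interval $(0,1)$, and all residues of $b/(dh)$ are
positive. By (\ref{residues}) they define a regular pair $(g,u_0)$ on a positive definite space $V'$. The Gram
matrix of the vectors $g^iu_0$ and the matrix of $g$ are close to the original ones. So over $\Q_p$ this pair is
isomorphic to a pair on $\VV$ near the given one, and we are in the situation of \S\ref{ss:cm}. Write
$$
F=(\Int-\Hor)+(\Hor-2\,\partial\!\Wh)+2\big(\partial\!\Wh+P'(1)\big).
$$
By Proposition \ref{Prop:vertical}, Proposition \ref{Prop:horizontal}, and Corollary \ref{Cor:derivative}, the
series $\theta[F]$ is modular. Its exponents lie in $p\Z_{(p)}$ by the first paragraph. So $\theta[F]=0$ by Lemma
\ref{Lem:vanishing}.

Only finitely many $\beta$ in the support of $F$ satisfy $Q(\beta)=Q(u_0)$ and $O^p(\beta)\ne0$. By shrinking
$\mathcal L$ we may exclude all of them except the invariants of $\pm u_0$. At these $O^p$ is positive, and
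$F(g,-u_0)=F(g,u_0)$. The vanishing of the coefficient of $q^{Q(u_0)}$ now gives $F(g,u_0)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} R.~Beuzart-Plessis, \emph{A new proof of the Jacquet-Rallis fundamental lemma}, Duke Math. J.
\textbf{170} (2021).

\bibitem{Bo} R.~Borcherds, \emph{The Gross-Kohnen-Zagier theorem in higher dimensions}, Duke Math. J.
\textbf{97} (1999).

\bibitem{BKY} J.~Bruinier, S.~Kudla, and T.~Yang, \emph{Special values of Green functions at big CM points},
Int. Math. Res. Not. (2012); arXiv:1008.1669.

\bibitem{BY} J.~Bruinier and T.~Yang, \emph{Faltings heights of CM cycles and derivatives of $L$-functions},
Invent. Math. \textbf{177} (2009).

\bibitem{BF} D.~Bump and S.~Friedberg, \emph{Metaplectic generating functions and Shimura integrals}, Proc.
Sympos. Pure Math. \textbf{66}, Part 2 (1999).

\bibitem{De} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. \textbf{67} (1987).

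\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GGP} W.~T.~Gan, B.~Gross, and D.~Prasad, \emph{Symplectic local root numbers, central critical
$L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque
\textbf{346} (2012).

\bibitem{Gi} D.~Ginzburg, \emph{Generating functions on covering groups}, Compos. Math. \textbf{154} (2018);
arXiv:1603.05784.

\bibitem{GK} B.~Gross and K.~Keating, \emph{On the intersection of modular correspondences}, Invent. Math.
\textbf{112} (1993).

\bibitem{HLZ} X.~He, C.~Li, and Y.~Zhu, \emph{Fine Deligne-Lusztig varieties and arithmetic fundamental lemmas},
Forum Math. Sigma \textbf{7} (2019); arXiv:1901.02870.

\bibitem{Ho} B.~Howard, \emph{Deforming endomorphisms of supersingular Barsotti-Tate groups}, 2009; posted on
arXiv in February 2012.

\bibitem{HM} B.~Howard and K.~Madapusi Pera, \emph{Arithmetic of Borcherds products}, Ast\'erisque \textbf{421}
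(2020); arXiv:1710.00347.

\bibitem{HP} B.~Howard and G.~Pappas, \emph{Rapoport-Zink spaces for spinor groups}, Compos. Math. \textbf{153}
(2017).

\bibitem{JL} H.~Jacquet and R.~Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math.
\textbf{114}, Springer, 1970.

\bibitem{KY} S.~Kudla and T.~Yang, \emph{Eisenstein series for $\SL(2)$}, Sci. China Math. \textbf{53} (2010).

\bibitem{LZ} C.~Li and W.~Zhang, \emph{On the arithmetic Siegel-Weil formula for GSpin Shimura varieties},
Invent. Math. \textbf{228} (2022); arXiv:2106.15038.

\bibitem{LZhu} C.~Li and Y.~Zhu, \emph{Arithmetic intersection on GSpin Rapoport-Zink spaces}, Compos. Math.
\textbf{154} (2018); arXiv:1702.07848.

\bibitem{MP} K.~Madapusi Pera, \emph{Integral canonical models for Spin Shimura varieties}, Compos. Math.
\textbf{152} (2016).

\bibitem{MW} Z.~Mao and C.~Wan, \emph{A relative trace formula for the orthogonal Gan-Gross-Prasad model and the
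proof of its fundamental lemma}, arXiv:2611.12724.

\bibitem{Mc} W.~McGraw, \emph{The rationality of vector valued modular forms associated with the Weil
representation}, Math. Ann. \textbf{326} (2003).

\bibitem{Mi} A.~Mihatsch, \emph{Local constancy of intersection numbers}, Algebra Number Theory \textbf{16}
(2022).

\bibitem{MZ} A.~Mihatsch and W.~Zhang, \emph{On the arithmetic fundamental lemma conjecture over a general
$p$-adic field}, arXiv:2104.02779.

\bibitem{Sc} J.~Schofer, \emph{Borcherds forms and generalizations of singular moduli}, J. Reine Angew. Math.
\textbf{629} (2009).

\bibitem{Z1} W.~Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. \textbf{188} (2012).

\bibitem{Z2} W.~Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. \textbf{193}
(2021).

\end{thebibliography}

\end{document}
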